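\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\g}{\mf g}
\newcommand{\h}{\mf h}
\newcommand{\C}{\mb C}
\newcommand{\OO}{\mc O}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Feigin--Frenkel center of a Kac--Moody algebra]
{The Feigin--Frenkel center of a Kac--Moody algebra and quantization of the monodromy}
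\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Feigin--Frenkel center of an arbitrary symmetrizable Kac--Moody
algebra $\g$ and, for untwisted affine $\g$, identify it with an algebra of
functions on affine opers. It follows that the non-local Hamiltonians of the
Gaudin models attached to $\g$, in particular the traces of the monodromy, admit
commuting quantizations. We also find their eigenvalues on Bethe vectors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

A \emph{Gaudin model} is specified by a Lie algebra $\g$ with a non-degenerate
invariant symmetric bilinear form, an element $\chi\in\g$, and distinct points
$z_1,\dots,z_N\in\C$. Its phase space is $\g^N$, and its Lax matrix is
\begin{equation}\label{eq:lax}
\Gamma(z)=\chi+\sum_{j=1}^N\frac{X_j}{z-z_j}\,,\qquad X_j\in\g\,.
\end{equation}
The functions $P(\Gamma(z))$, with $P$ an invariant function on $\g$, are in
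involution. To \emph{quantize} the model is to lift them to commuting elements of
a completion of $U(\g)^{\otimes N}$. The quadratic invariant gives
\begin{equation}\label{eq:H}
H_j=\chi^{(j)}+\sum_{l\neq j}\sum_a\frac{v_a^{(j)}\,v^{a(l)}}{z_j-z_l}\,,
\end{equation}
where $\{v_a\}$ and $\{v^a\}$ are dual bases of $\g$. These operators, and the
Bethe ansatz for them, make sense for every symmetrizable Kac--Moody algebra
\cite{SV91,RV95}.

For finite-dimensional simple $\g$ the quantization is provided by the
\emph{Feigin--Frenkel center}, the space of $\g[t]$-invariants in the vacuum
module $U(t^{-1}\g[t^{-1}])$ at the critical level. It is isomorphic to the
algebra of functions on opers for the Langlands dual algebra ${}^L\g$ \cite{FF92}.
Its image in $U(\g)^{\otimes N}$ is commutative, and acts on a Bethe vector through
the corresponding oper \cite{FFR94,Ry06,FFT10}.

If $\g$ is affine, then \eqref{eq:lax} is a connection on a circle, and the Gaudin
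model is an integrable field theory; many sigma models arise in this way
\cite{Vi20}. The basic invariants are now the traces of the \emph{monodromy}.
Their quantization is an old problem. The Poisson bracket of the connection
contains the derivative of the delta function \cite{Ma86}, which prevents a direct
use of the quantum inverse scattering method.

Feigin and Frenkel \cite{FF07} proposed that the quantum Hamiltonians should come
from a center attached to the double affine algebra, and that this center should
be described by affine ${}^L\g$-opers. No definition of it was available, and they
took its properties as a postulate. Lacroix, Vicedo and Young \cite{LVY18a}
summarize the resulting problem in two questions. Do the $H_j$ lie in a larger
commutative algebra, for which the Bethe vectors are still eigenvectors? If so,
what are the eigenvalues?

Several partial results are known. A procedure for obtaining non-local
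Hamiltonians, modelled on the quantum KdV construction of \cite{BLZ96}, is outlined
in \cite{FF07}. Kac \cite{K84} described the center of a completion of $U(\g)$, and
Alekseev and Monnier \cite{AM07} used it to quantize the monodromy for $N=1$,
$\chi=0$, where there is no spectral parameter. For $\chi$ the scaling element, the
traces of the monodromy are the Kondo line defects. Their commutativity is
supported by physical arguments, and by computations in low orders of perturbation
theory for $\widehat{\mf{sl}}_2$; see \cite{BG04,GLW20,GLVW20} and the recent
account in \cite{LM26}. Young \cite{Yo20} found a double loop analogue of the free
field homomorphism on which the proof in \cite{FF92} rests. We know of no earlier
construction of the center itself, and of no proof that the monodromy can be
quantized to all orders, even for $\widehat{\mf{sl}}_2$.

Our starting point is an idea of De Sole, Jibladze, Kac and Valeri \cite{DSJKV20}.
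The Drinfeld--Sokolov method \cite{DS85} conjugates a Lax operator into the
centralizer of its leading term, which is assumed to be semisimple. They observed
that for an arbitrary leading term one can still conjugate into the centralizer of
its \emph{semisimple part}, and they deduced the integrability of classical affine
$W$-algebras. We prove a quantum version of this reduction. In our situation the
centralizer is a finite-dimensional reductive Lie algebra, so the theorem of Feigin
and Frenkel applies to it. This gives the center locally, also at the points where
the monodromy is not semisimple, and the local pieces can then be glued.

A second ingredient is needed, because the action of $\g[t]$ on a completed vacuum
module diverges when $\dim\g=\infty$. We show that the Chevalley complex of this
action, at the critical level, nevertheless exists as a differential graded algebra
(Proposition \ref{prop:d}).

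We obtain the following results.
\begin{enumerate}[(1)]
\item For every symmetrizable $\g$ there is a commutative algebra $\mf z$, locally
isomorphic to the completed Feigin--Frenkel center of the centralizer (Theorem
\ref{thm:center} and Lemma \ref{lem:finite}).
\item For untwisted affine $\g$, the algebra $\mf z$ is isomorphic to an algebra of
functions on ${}^L\g$-opers, and every classical invariant lifts to it (Theorem
\ref{thm:opers}).
\item For every symmetrizable $\g$ there are higher Gaudin Hamiltonians, provided
that $\chi$ is admissible (Definition \ref{def:adm}), or that $\chi$ is any element
of the Cartan subalgebra and one highest weight is generic. On Bethe vectors they
act through Miura opers (Theorems \ref{thm:infinity}, \ref{thm:site} and
\ref{thm:bethe}). This answers both questions above in these cases.
\item In all untwisted affine types the traces of the monodromy have commuting
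quantizations, to all orders in $\hbar$. In the Kondo case this holds at every
level, to all orders in the coupling (Theorem \ref{thm:main}).
\end{enumerate}
The algebra $\mf z$ is completed with respect to the number of derivatives in $z$,
so the series in (2) and (4) are formal. The \emph{local} Hamiltonians of
\cite{LVY18a,LVY18b,FY22} are a separate problem, which is not treated here.

Section \ref{sec:2} describes the classical Hamiltonians. In Section \ref{sec:3} we
define the center and prove the reduction to the centralizer. Section \ref{sec:4}
relates the center to opers, and Section \ref{sec:5} applies it to Gaudin models.
We work over $\C$.

\section{Admissible elements. Classical Hamiltonians}\label{sec:2}

\subsection{Setup}

Let $\g=\mf n_-\oplus\h\oplus\mf n_+$ be a symmetrizable Kac--Moody algebra
\cite{K90}, with roots $\Delta$, simple roots $\alpha_i$ ($i\in I$) and Weyl group
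$W$. We identify $\h^*$ with $\h$ by the invariant form $(\cdot\,|\,\cdot)$, and fix
$\rho\in\h$ with $2(\rho|\alpha_i)=(\alpha_i|\alpha_i)$. Let $\{e_\beta\}$ and
$\{f_\beta\}$ be dual bases of root vectors in $\mf n_+$ and $\mf n_-$, where $\beta$
runs over the positive roots with multiplicities. Thus $[e_\beta,f_\beta]=\beta$.

For $J\subset I$, let $\Delta_J$ and $W_J$ be the corresponding root subsystem and
subgroup, and put
$$
\g_J=\h\oplus\bigoplus_{\alpha\in\Delta_J}\g_\alpha\,,\qquad
\mf m_J=\bigoplus_{\alpha\in\Delta\setminus\Delta_J}\g_\alpha\,.
$$
We say that $J$ is of \emph{finite type} if $\dim\g_J<\infty$. Then $\g_J$ is
reductive, and $\mf m_J$ is a direct sum of finite-dimensional $\g_J$-modules.

\subsection{Admissible elements}

\begin{definition}\label{def:adm}
An element $\chi=\chi_s+\chi_n$ of $\g$ is \emph{admissible} if $\chi_s\in\h$, the
centralizer of $\chi_s$ is $\g_J$ with $J$ of finite type, and
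$\chi_n\in\g_J\cap\mf n_+$.
\end{definition}

The next lemma is the argument of \cite[Sec.~4.2]{DSJKV20} in our setting.

\begin{lemma}\label{lem:DS}
Let $\chi$ be admissible and $\Gamma(z)\in\chi+z^{-1}\g[[z^{-1}]]$. There are unique
$U(z)\in z^{-1}\mf m_J[[z^{-1}]]$ and $Y(z)\in\chi+z^{-1}\g_J[[z^{-1}]]$ with
$e^{\ad U(z)}\Gamma(z)=Y(z)$.
\end{lemma}
\begin{proof}
The coefficient of $z^{-n}$ expresses $Y_n+[\chi,U_n]$ through the previous
coefficients. The operator $\ad\chi$ is invertible on $\mf m_J$, because its
semisimple part $\ad\chi_s$ is.
\end{proof}

Apply the lemma to \eqref{eq:lax}. The coefficients of the series $P(Y(z))$, where
$P$ is an invariant polynomial on $\g_J$, are the \emph{classical Hamiltonians} of
the model.

\begin{example}\label{ex:affine}
Let $\g=\mathring\g[\xi,\xi^{-1}]\oplus\C K\oplus\C D$ be untwisted affine. An
element $\Gamma\in\varphi D+A(\xi)+\C K$ with $\varphi=(K|\Gamma)\neq0$ defines the
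connection $\varphi\,\xi\partial_\xi+A(\xi)$ on the unit circle. For a
finite-dimensional $\mathring\g$-module $V$, let $\tau_V(\Gamma)$ be the trace of
its monodromy in $V$. This function is $\g$-invariant.

The element $\chi=D$ is admissible, with $\g_J=\mathring\g\oplus\C K\oplus\C D$. For
$N=1$, $z_1=0$ and $X_1=kD+A(\xi)$ we get the trace of the monodromy of
$\xi\partial_\xi+A(\xi)/(z+k)$. This is the classical Kondo line with coupling
$1/(z+k)$.
\end{example}

\section{The center and the gauge complex}\label{sec:3}

\subsection{Definition of the center}

For a function $u(z)$ put $\nabla u=\frac{u(z)-u(w)}{z-w}$. Consider the Lie algebra
spanned by symbols $\partial^nx(z)$, $n\geq0$, linear in $x\in\g$, whose brackets are
the Taylor coefficients of
\begin{equation}\label{eq:rel}
[x(z),y(w)]=-\nabla[x,y]\,.
\end{equation}
It is identified with $t^{-1}\g[t^{-1}]$ by $xt^{-n-1}=-\partial^nx(z)/n!$. Note that
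each commutator adds one derivative. Define the $\h$-valued variable $\nu$ by
$(h|\nu)=h(z)$, $h\in\h$. The elements $h(z)$ generate the algebra $\C[\h]$ of
polynomials in $\nu$.

We complete the enveloping algebra, following \cite{K84}. A \emph{coefficient ring}
is an integral domain $\OO\supset\C[\h]$ to which the constant vector fields extend
as commuting derivations. We shall use rational functions, formal power series at a
point, and holomorphic functions on a domain.

A \emph{factor} is a generator $\partial^nx(z)$, where $x$ is $e_\beta$, $f_\beta$ or
a basis vector of $\h$, and $n\geq1$ in the last case. A \emph{monomial} is an
ordered product of factors $m_-m_0m_+$, whose three parts come from $\mf n_-$, $\h$
and $\mf n_+$. It has a weight in the root lattice. Its \emph{order} is the number of
derivatives, its \emph{height} is the height of the weight of $m_+$, and its
\emph{size} is the number of factors plus three times the order. There are finitely
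many monomials of given weight, order and height.

Let $\mc U(\OO)$ be the direct sum, over all weights, of the spaces of possibly
infinite sums
$$
\sum m_-\,F(\nu)\,m_0\,m_+\,,\qquad F\in\OO\,,
$$
of that weight. An operation on such sums is \emph{continuous} if only finitely many
monomials contribute to any given one.

\begin{lemma}\label{lem:ext}
\begin{enumerate}[(a)]
\item The product extends continuously to $\mc U(\OO)$. Order and size define
decreasing algebra filtrations, with commutative associated graded algebras.
\item Let $u_1,\dots,u_l\in\mc U(\C[\h])$ be commuting elements of weight zero, and
let $p_a(\nu)$ be the coefficient of the empty monomial in $u_a$. For a polynomial
$F$, each coefficient of $F(u)$ is a finite sum
$\sum_\gamma c_\gamma(\nu)(\partial^\gamma F)(p(\nu))$, with $c_\gamma\in\C[\h]$
independent of $F$. The same holds for the image of $F(u)$ under a derivation.
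\end{enumerate}
\end{lemma}
\begin{proof}
(a) For a factor $y$ of weight $\alpha$ we have
$Fy=\sum_k\frac1{k!}(\sigma^ky)\,\partial_\alpha^kF$, where
$\sigma(\partial^nx(z))=-\partial^{n+1}x(z)/(n+1)$. Hence every reordering raises
both order and size. In a product of two monomials, normal ordering cannot decrease
the height of the right one, or the depth of the part $m_-$ of the left one. So each
coefficient of a product is a finite sum of bidifferential operators. These make
sense over $\OO$, and associativity follows from the polynomial case.

(b) Fix $\nu_0\in\h$, and add to the size the order of vanishing of the coefficient
at $\nu_0$. This is again an algebra filtration, and $u_a-p_a(\nu_0)$ lies in its
first step. So the coefficient of a monomial of size $n$, evaluated at $\nu_0$,
depends only on the $(n+1)$-jet of $F$ at $p(\nu_0)$. Now expand $F$ in its Taylor
series at that point.
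\end{proof}

By (b), applied to the elements $h(z)$, continuous derivations and identities between
them extend from $\C[\h]$ to every $\OO$. We use this without further mention.

\begin{definition}\label{def:center}
The \emph{Feigin--Frenkel center} $\mf z(\OO)$ is the centralizer, in the weight zero
part of $\mc U(\OO)$, of
\begin{equation}\label{eq:S}
S=(\nu|\nu)-2(\rho|\partial\nu)+2\sum_{\beta>0}f_\beta(z)e_\beta(z)\,.
\end{equation}
\end{definition}

The definition is suggested by Rybnikov's theorem \cite{Ry08} that, for
finite-dimensional simple $\g$, the usual center is the centralizer of $S$ in
$U(t^{-1}\g[t^{-1}])$.

\subsection{The gauge complex}

Adjoin odd generators $\partial^n\bar x(z)$, called \emph{ghosts}, which anticommute
with each other and satisfy
\begin{equation}\label{eq:mixed}
[x(z),\bar y(w)]=-\nabla\overline{[x,y]}\,.
\end{equation}
In other words, replace $\g$ by $\g\otimes\C[\epsilon]$ with $\epsilon$ odd. All
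ghosts are counted as factors. Completing as above, we get a superalgebra
$\mc C(\OO)$, graded by the number of ghosts, with $\mc C^0(\OO)=\mc U(\OO)$. Lemma
\ref{lem:ext} holds for it. It has an odd derivation $s$ with $s\bar x(z)=x(z)$ and
$sx(z)=0$, commuting with $\partial$.

Introduce the formal sums $\Gamma(z)=\sum_av^a(z)\,v_a$ and
$c(z)=\sum_a\overline{v^a}(z)\,v_a$, and put
\begin{equation}\label{eq:d}
d\bar x(z)=\tfrac12\big(x\,\big|\,[c(z),c(z)]\big)\,,\qquad
dx(z)=-s\,d\bar x(z)\,.
\end{equation}
The first sum is infinite. Since ghosts anticommute, it can be put in normal order
without producing any correction, so both expressions lie in $\mc C(\OO)$. The second
one is the gauge variation $(x|[c(z),\Gamma(z)])$, with all products symmetrized.

\begin{proposition}\label{prop:d}
Formulas \eqref{eq:d} define a continuous odd derivation $d$ of $\mc C(\OO)$,
commuting with $\partial$, and $d^2=0$.
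\end{proposition}
\begin{proof}
We check that $d$ respects the relations. For two ghosts this is clear. For
\eqref{eq:mixed}, both brackets below lie in the supercommutative algebra of ghosts,
so that ordering plays no role:
$$
[dx(z),\bar y(w)]+[x(z),d\bar y(w)]
=-\big(x\,\big|\,[c(z),[y,\nabla c]]\big)+\big(y\,\big|\,[[x,\nabla c],c(w)]\big)\,.
$$
The terms containing both $c(z)$ and $c(w)$ cancel by invariance of the form. By the
Jacobi identity the others add up to $-\frac12([x,y]\,|\,\nabla[c,c])$, which is
$d[x(z),\bar y(w)]$. Applying $s$ to the identity just proved, we get
$[dx(z),y(w)]+[x(z),dy(w)]=d[x(z),y(w)]$.

The derivation $d$ lowers neither order nor height, so it is continuous. It
anticommutes with $s$, as one sees on generators. The derivation $d^2$ kills the
ghosts by the Jacobi identity. It commutes with $s$, so it kills $x(z)$ too.
\end{proof}

This presentation resembles the Weil algebra, and the reduced BRST complex of
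\cite{KW04}. For $\dim\g<\infty$ it gives the Chevalley differential of the critical
vacuum module (see Section \ref{sec:4.1}), whose cohomology is studied in
\cite{FT06}.

For $y\in\g$, let $\iota_y$ be the odd derivation which sends $\bar x(z)$ to $(x|y)$
and kills all other generators. By \eqref{eq:d}, the derivation
\begin{equation}\label{eq:ad}
\ad_y:=-[d,\iota_y]
\end{equation}
acts on the generators by $x\mapsto[y,x]$. It commutes with $d$.

We also need the \emph{two-point} version of $\mc C(\OO)$. It has two sets of
generators, at $z$ and at $w$, and a central element $(z-w)^{-1}$, which has order
one and is not a factor. Between the two sets, \eqref{eq:rel} and \eqref{eq:mixed}
hold literally. The coefficients are functions on $\h\times\h$. Everything above
applies to it unchanged.

\subsection{Reduction to the centralizer}

For $J\subset I$, order the factors so that those from $\mf m_J$ stand at the two
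ends of a monomial. In weight zero, the sums of monomials containing such a factor
form a two-sided ideal $\mc K_J$. Indeed, it is the weight zero part both of the
closed left ideal generated by the factors from $\mf m_J\cap\mf n_+$, and of the
closed right ideal generated by those from $\mf m_J\cap\mf n_-$. The quotient map
$\HC_J$ is the \emph{Harish-Chandra homomorphism} onto the weight zero part of the
algebra $\mc C_J(\OO)$ attached to $\g_J$.

By \eqref{eq:d}, $\HC_J$ commutes with $d$, since ghosts can be reordered freely and
$s$ preserves the left ideal above. We write $\HC=\HC_\emptyset$. Its target is
supercommutative and has zero differential.

The following is the quantum version of Lemma \ref{lem:DS}.

\begin{proposition}\label{prop:red}
Suppose that $(\alpha|\nu)$ is invertible in $\OO$ for all
$\alpha\in\Delta\setminus\Delta_J$. Then $\HC_J$ is a quasi-isomorphism. It remains
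one modulo terms of order $\geq k$, for every $k$. The same holds in the two-point
version, if these roots are invertible at both points.
\end{proposition}
\begin{proof}
We have to show that $\mc K_J$ is acyclic. It is complete for the filtration by size,
so it suffices to treat the associated graded complex. The only terms of
\eqref{eq:d} which do not raise the size are those where $\Gamma$ is replaced by
$\nu$. So the graded differential is the $\OO$-linear derivation which kills the
ghosts and the Cartan factors, and acts by
$$
\partial^nx(z)\mapsto(\alpha|\nu)\,\partial^n\bar x(z)\,,\qquad x\in\g_\alpha\,.
$$
Consider the odd derivation sending $\partial^n\bar x(z)$ to
$(\alpha|\nu)^{-1}\partial^nx(z)$ for $x\in\g_\alpha\subset\mf m_J$, and all other
factors to zero. Its bracket with the differential counts the factors from
$\mf m_J$, and so is invertible on $\mc K_J$. This homotopy preserves the order. For
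two points, add the two homotopies.
\end{proof}

Denote by $\mf z_J(\OO)$ the algebra of cocycles of weight zero in $\mc C_J^0(\OO)$.

\begin{theorem}\label{thm:center}
\begin{enumerate}[(a)]
\item $\mf z(\OO)$ is the algebra of cocycles of weight zero in $\mc C^0(\OO)$. It is
commutative, it is killed by all $\ad_y$, and $\HC$ is injective on it.
\item If $Z,Z'\in\mf z(\OO)$, then $[Z(z),Z'(w)]=0$ in the two-point algebra.
\item Under the assumption of Proposition \ref{prop:red}, the map
$\HC_J:\mf z(\OO)\to\mf z_J(\OO)$ is an isomorphism of algebras filtered by order.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:red} with $J=\emptyset$ over the field of fractions of
$\OO$. It shows that $\HC$ embeds the algebra of cocycles of degree and weight zero
into a commutative algebra, for one point as well as for two. So these cocycles
commute. They are killed by $\ad_y$, by \eqref{eq:ad}. All claims will follow once we
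identify them with $\mf z(\OO)$.

First we show that $dS=0$. For $i\in I$, the element $S$ is the sum of three terms:
$\sum v^a(z)v_a(z)$ taken over dual bases of $\g_{\{i\}}$, the element
$(\alpha_i-2\rho|\partial\nu)$, and $2\sum_{\beta\neq\alpha_i}f_\beta(z)e_\beta(z)$.
Each is $\g_{\{i\}}$-invariant. Hence $S$ and $dS$ are $\g$-invariant. The part of
order zero of $dS$ is $2(\Gamma|[c,\Gamma])=0$. Each commutator trades a generator for
a derivative, so
$$
dS=B_1(\partial c,\Gamma)+B_2(c,\partial\Gamma)+\partial^2\bar h(z)\,,
$$
written in normal order, where $h\in\h$ and $B_1,B_2$ are invariant bilinear forms on
$\g$. Since $\HC(dS)=0$, we have $h=0$, and the forms vanish on $\h\times\h$. They
then vanish on $\g_\alpha\times\g_{-\alpha}$ as well, because
$B_p([h',x],y)=B_p(h',[x,y])$ for $h'\in\h$. Thus $dS=0$, and all our cocycles lie in
$\mf z(\OO)$.

Conversely, let $Z\in\mf z(\OO)$. Over the field of fractions we can subtract a
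cocycle with the same image under $\HC$. So it suffices to show that $\HC(Z)=0$
implies $Z=0$. The bracket with $S$ raises the size by at least three. Its leading
part comes from $(\nu|\nu)$, and is the derivation
\begin{equation}\label{eq:shift}
\partial^nx(z)\mapsto-\tfrac2{n+1}(\alpha|\nu)\,\partial^{n+1}x(z)\,,\qquad
x\in\g_\alpha\,.
\end{equation}
The part of lowest size of $Z$ is killed by \eqref{eq:shift}. Split it according to
the multiset of root vectors that occur. Each piece is a polynomial in the root
factors without constant term, and is killed by \eqref{eq:shift}. Looking at the
highest derivative of a root factor, we see that it is zero.
\end{proof}

\section{The center and opers}\label{sec:4}

\subsection{Finite type}\label{sec:4.1}

Let $J$ be of finite type, and let $\kappa$ be the Killing form of $\g_J$. In
$\mc C_J$, write $x_{-m-1}=-\partial^mx(z)/m!$ and $c(z+t)=\sum c_nt^n$. Moving the
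ghosts to the left in \eqref{eq:d}, we find
$$
dx_{-m-1}=-\sum_{n=0}^m[c_n,x]_{n-m-1}+\frac{m+1}2\,\kappa(c_{m+1},x)\,.
$$
By \eqref{eq:mixed}, the commutator with $x_{-m-1}$ sends $c_n$ to $[c_{m+n+1},x]$.
Induction on the degree of $u\in U(t^{-1}\g_J[t^{-1}])$ now gives
$$
du=-\sum_{n\geq0}(c_nt^n)\cdot u\,,
$$
where $\g_J[t]$ acts as in the vacuum module of level $-\frac12\kappa$. So the
polynomial cocycles form the usual Feigin--Frenkel center of $\g_J$.

Let $P_1,\dots,P_l$, $l=\dim\h$, be homogeneous generators of $\C[\g_J]^{\g_J}$. We
use two known theorems; both are proved in \cite{Fr07}.
\begin{enumerate}[(i)]
\item \cite{RT92} The $\g_J[t]$-invariant differential polynomials in $\Gamma$ form
the polynomial algebra on the $\partial^nP_a(\Gamma)$.
\item \cite{FF92} There are polynomial cocycles $S_a$ of the form $P_a(\Gamma)$ plus
terms of positive order.
\end{enumerate}

\begin{lemma}\label{lem:finite}
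Let $B\subset\h$ be a connected $W_J$-stable open set. Assume that it contains a
$W_J$-fixed point $\nu_0$, and meets each hyperplane $(\alpha|\nu)=0$,
$\alpha\in\Delta_J$, in a connected set. Then $\mf z_J(\OO(B))$ consists of the sums
\begin{equation}\label{eq:sums}
\sum_{q}F_q(S_1,\dots,S_l)\,q\,,
\end{equation}
where $q$ runs over the monomials in $\partial^nS_a$, $n\geq1$, and $F_q$ is
holomorphic on $B/W_J$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ext}(b), the sums \eqref{eq:sums} are defined and are cocycles.
Conversely, let $Z_k$ be the part of lowest order of a cocycle $Z$. It is a
$\g_J[t]$-invariant formal function. Since $\nu_0$ is central in $\g_J$, the
homogeneous terms of its Taylor series at $\nu_0$ are invariant polynomials. By (i),
$Z_k=\sum_qF_q(P)\,q(P)$ with formal power series $F_q$.

Restrict this identity to $\h$. Away from the root hyperplanes the $P_a$ are local
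coordinates. So $F_q(P(\nu))$ is meromorphic on $B$, with poles only on these
hyperplanes. It is regular and $W_J$-invariant at $\nu_0$, hence on all of $B$.
Subtracting the corresponding sum \eqref{eq:sums} raises the order of $Z$, and we
continue by induction.
\end{proof}

For $J=\{i\}$, the elements $\HC(S_a)$ can be taken to be the linear functions
$(h|\nu)$ with $(h|\alpha_i)=0$, together with the \emph{Miura transform}
\begin{equation}\label{eq:miura}
b_i^2-\partial b_i\,,\qquad b_i=\frac{(\alpha_i|\nu)}{(\alpha_i|\alpha_i)}\,.
\end{equation}

\subsection{The Weyl group}

Let $\tilde s_i$ be the standard lift of a simple reflection to an automorphism of
$\g$.

\begin{lemma}\label{lem:weyl}
The automorphisms $\tilde s_i$ induce isomorphisms
$w:\mf z(\OO(B))\to\mf z(\OO(wB))$, which define an action of $W$ and preserve the
order. If $B$ is as in Lemma \ref{lem:finite}, and no root outside $\Delta_J$
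vanishes on $B$, then $W_J$ acts trivially on $\mf z(\OO(B))$.
\end{lemma}
\begin{proof}
Apply $\tilde s_i$ to a monomial and restore the normal order. This decreases neither
the order, nor the size, nor the height counted without $\alpha_i$. Only finitely
many positive roots have a given height without $\alpha_i$, and the size bounds the
number of factors. Hence $\tilde s_i$ is continuous. It commutes with $d$, as it
preserves the bracket and the form. In weight zero the action factors through $W$.

For $i\in J$, the automorphism $\tilde s_i$ commutes with $\HC_J$ and fixes the
$S_a$. The last claim follows from Theorem \ref{thm:center}(c) and Lemma
\ref{lem:finite}.
\end{proof}

\subsection{Affine type}\label{sec:4.3}

Let $\g$ be untwisted affine, and let $\Omega=\{\nu\in\h\mid\varphi\neq0\}$, where
$\varphi=(K|\nu)$. Let $\mathring\nu$ be the projection of $\nu$ to the Cartan
subalgebra $\mathring\h$ of $\mathring\g$. The functions $\mathring\nu/\varphi$,
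$\varphi$ and $(\nu|\nu)$ identify $\Omega$ with
$\mathring\h\times\C^\times\times\C$, and $W$ acts on the first factor as the affine
Weyl group. Hence
$$
X:=\Omega/W\simeq(T/\mathring W)\times\C^\times\times\C\,,
$$
where $T$ is the maximal torus of the simply connected group of $\mathring\g$ and
$\mathring W$ is its Weyl group. Since $T/\mathring W$ is an affine space, $X$ is a
Stein manifold. No imaginary root vanishes on $\Omega$, and the real root hyperplanes
are locally finite there.

Let $\mc J_k$ be the sheaf of functions on jets of curves in $X$ which are
holomorphic in the point, polynomial in the derivatives, and of order $k$. It is a
locally free $\OO_X$-module of finite rank.

Let $\mc W_i=\HC\big(\mf z_{\{i\}}(\OO(\Omega))\big)$. By Lemma \ref{lem:finite}, it
consists of the differential series which depend on $b_i$ only through
\eqref{eq:miura}. Attach to $\nu$ the Miura ${}^L\g$-oper
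$\partial_z+p_{-1}-\nu(z)$, where $p_{-1}$ is the sum of the negative Chevalley
generators of ${}^L\g$. The elements of $\mc W_i$ are the functions of its gauge class
under the $i$th simple root subgroup. In finite type the intersection of these
algebras is the algebra of functions on opers \cite{Fr07}. Accordingly, we call
$\bigcap_{i\in I}\mc W_i$ the algebra of \emph{functions on affine opers}.

\begin{theorem}\label{thm:opers}
The Harish-Chandra homomorphism is an isomorphism
$$
\mf z(\OO(\Omega))\xrightarrow{\ \sim\ }\bigcap_{i\in I}\mc W_i\,.
$$
For the filtration by order, the associated graded algebra of either side is
$\bigoplus_kH^0(X,\mc J_k)$.
\end{theorem}
\begin{proof}
For an open set in $X$, take the $W$-invariant elements of the center over its
preimage in $\Omega$, component by component. This defines a sheaf $\mc Z$ on $X$.
It is filtered by the subsheaves $\mc Z_k$ of elements of order $\geq k$, and
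$\mc Z=\varprojlim\mc Z/\mc Z_k$.

Every point of $\Omega$ is conjugate to a point $\nu_0$ with centralizer $\g_J$ and
stabilizer $W_J$, where $J$ is of finite type. Let $B$ be a small $W_J$-stable ball
around $\nu_0$. By Lemma \ref{lem:weyl} and Theorem \ref{thm:center}(c),
$$
\mc Z(B/W_J)=\mf z(\OO(B))\simeq\mf z_J(\OO(B))\,.
$$
By Lemma \ref{lem:finite}, restricting the part of order $k$ to $\h$ therefore gives
an isomorphism $\mc Z_k/\mc Z_{k+1}\simeq\mc J_k$. By Cartan's Theorem B,
$H^1(X,\mc J_n)=0$ for all $n$. So a global section of $\mc J_k$ lifts successively
to $\mc Z_k/\mc Z_n$ for all $n$, and hence to $\mc Z_k$.

The map $\HC$ is injective, and it takes values in each $\mc W_i$, because it factors
through $\HC_{\{i\}}$. Let $F\in\bigcap\mc W_i$, and let $F_k$ be its part of lowest
order. For every $i$, this is a function on jets of curves in
$\Omega/\langle s_i\rangle$. So $F_k$ is $W$-invariant, and defines a section of
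$\mc J_k$ away from the images of the root hyperplanes. This section is regular at
their generic points, since every real root is conjugate to a simple one. By
Hartogs' theorem, $F_k\in H^0(X,\mc J_k)$. Lifting $F_k$, subtracting and repeating,
we see that $F$ is in the image of $\HC$. This proves both claims.
\end{proof}

\section{Quantum Gaudin Hamiltonians}\label{sec:5}

Let $U_\hbar$ be the enveloping algebra of $\g^N$ over $\C[\hbar]$, with the bracket
multiplied by $\hbar$. At $\hbar=0$ it is the algebra of polynomial functions of
$X_1,\dots,X_N$, and at $\hbar=1$ it is $U(\g)^{\otimes N}$. The substitution
\begin{equation}\label{eq:ev}
\ev:\ \partial^nx(z)\mapsto(\hbar\partial_z)^n
\Big((\chi|x)+\sum_{j=1}^N\frac{x^{(j)}}{z-z_j}\Big)\,,\qquad
\frac1{z-w}\mapsto\frac\hbar{z-w}
\end{equation}
respects \eqref{eq:rel}. The element $\ev(S)$ is a rational function of $z$, with
residue $2H_j$ at $z_j$.

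Suppose that $\ev$ extends continuously to the completed one-point and two-point
algebras. By Theorem \ref{thm:center}, the elements $\ev(Z)$, $Z\in\mf z(\OO)$, then
have the following property:
\begin{itemize}
\item[$(*)$] they commute with each other for all values of the spectral parameters,
with the $H_j$, and with $\sum_jy^{(j)}$ whenever $[y,\chi]=0$.
\end{itemize}
We shall use three such extensions.

\subsection{Expansion at infinity}

Let $\widehat U_\hbar$ be the completion of $U_\hbar$ with respect to height. At
$\hbar=1$ it acts on all tensor products of highest weight modules.

\begin{theorem}\label{thm:infinity}
Let $\g$ be symmetrizable, let $\chi$ be admissible, and let $\OO$ be the ring of
formal power series at $\chi_s$.
\begin{enumerate}[(a)]
\item Formula \eqref{eq:ev} defines a homomorphism
$\mf z(\OO)\to\widehat U_\hbar[[z^{-1}]]$ with property $(*)$. The coefficient of
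$z^{-n}$ has degree at most $n$ in $\hbar$ and the generators.
\item For every invariant polynomial $P$ on $\g_J$ there is $Z_P\in\mf z(\OO)$ such
that $\ev(Z_P)$ equals $P(Y(z))$ at $\hbar=0$.
\end{enumerate}
Thus all classical Hamiltonians of the model have commuting quantizations.
\end{theorem}
\begin{proof}
(a) The image of $\partial^nx(z)$ is $O(z^{-n-1})$, apart from the constant
$(\chi|x)$ for $n=0$. In particular the image of $\nu-\chi_s$ is $O(z^{-1})$. The
constant vanishes for $x\in\mf n_+$, so $\ev$ does not lower the height. Hence
finitely many monomials contribute to a given power of $z$ and a given height, and
$\ev$ is continuous. For two points, we complete
$\C[z^{-1},w^{-1},(z-w)^{-1}]$ by the total degree.

(b) By fact (ii) of Section \ref{sec:4.1}, some element of $\mf z_J(\OO)$ has $P$ as
its part of order zero. Let $Z_P$ be its preimage under $\HC_J$, which exists by
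Theorem \ref{thm:center}(c). At $\hbar=0$ only the part $Z_0$ of order zero survives.
It is a $\g$-invariant formal function whose restriction to $\g_J$ is $P$. By Lemma
\ref{lem:DS}, $Z_0(\Gamma(z))=Z_0(Y(z))=P(Y(z))$.
\end{proof}

\begin{example}\label{ex:Za}
For $a\in\h$, let $Z_a$ be the element of the center with $\HC(Z_a)=(a|\nu)$, over
the ring obtained from $\C[\h]$ by inverting all roots. It begins with
$$
Z_a=(a|\nu)+\sum_{\beta>0}f_\beta(z)\frac{(a|\beta)}{(\beta|\nu)}e_\beta(z)+\dots
$$
For $N=1$, $z_1=0$ and regular $\chi\in\h$, the coefficients of $z^{-1}$ and $z^{-2}$
in $\ev(Z_a)$ are $a$ and
$\sum_\beta\frac{(a|\beta)}{(\beta|\chi)}f_\beta e_\beta$. Together with the higher
coefficients, they generate the Kac--Moody analogue of the quantum shift of argument
algebra of \cite{Ry06,FFT10}.
\end{example}

\subsection{Expansion at a marked point}

Now let $\chi\in\h$ be arbitrary; the case $\chi=0$ is the model of \cite{LVY18a}. We
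may assume that $z_1=0$. Let $\lambda$ be the $\h$-valued variable with
$(h|\lambda)=h^{(1)}$.

\begin{theorem}\label{thm:site}
The expansion of $\ev(Z_a)$ at $z=0$ has the form $\sum_{n\geq0}Z_{a,n}z^{n-1}$,
where $Z_{a,n}$ is a normally ordered series whose coefficients are rational in
$\lambda$ and $\hbar$. At $\hbar=1$ the $Z_{a,n}$ act, with property $(*)$, on every
tensor product of highest weight modules whose first highest weight lies outside a
fixed countable union of hypersurfaces.
\end{theorem}
\begin{proof}
Factor $\ev$ through the direct sum of Lie algebras $\g\oplus t\g[t]$, with the
bracket multiplied by $\hbar$. Denote the generators by $x_0$ and $x_n$, $n\geq1$, and
put
$$
x(z)\mapsto\frac{x_0}z-\sum_{n\geq1}x_nz^{n-1}\,,\qquad x_0\mapsto x^{(1)}\,,\qquad
x_n\mapsto\sum_{j\geq2}\frac{x^{(j)}}{z_j^n}-\delta_{n1}(\chi|x)\,.
$$
Complete its enveloping algebra as before, with coefficients rational in $\lambda$,
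and with the power of $\hbar$ as the order.

By uniqueness, $Z_a$ is homogeneous of degree one, if $\partial^nx(z)$ has degree
$n+1$. Its image therefore has the stated form, with coefficients in
$\C(\h)[[\hbar]]$. The element $Z_{a,n}$ has degree $n$ in $t$, and is homogeneous of
degree one in $\hbar$ and the generators. By Theorem \ref{thm:center}(b), these
elements commute with each other and with the image of $S$. In particular they
commute with $H=\sum_b(v_b)_0(v^b)_1$.

We prove rationality by induction on the height. In height zero the coefficients are
polynomial. For fixed $n$ and fixed height there are finitely many monomials. The
operator $[H,\cdot\,]$ does not lower the height, and its part $L$ which preserves
the height is a matrix over $\C[\lambda,\hbar]$. So the equation $[H,Z_{a,n}]=0$ reads
$Lu=u'$. Here $u$ is the vector of coefficients in the given height, and $u'$ is a
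polynomial combination of coefficients of smaller height, with shifted arguments.

It remains to see that $L$ is injective in positive height. It vanishes at $\hbar=0$.
In its term linear in $\hbar$, the part which does not increase the number of factors
is the derivation $x_m\mapsto\pm(\alpha|\lambda)x_{m+1}$, $x\in\g_\alpha$. This is
injective for the same reason as \eqref{eq:shift}. So $L$ has a rational left
inverse, and $u$ is rational.

By homogeneity we can put $\hbar=1$. The resulting operators are defined as soon as
no denominator vanishes at a weight of the first module.
\end{proof}

\subsection{Eigenvalues}

Let $M_1,\dots,M_N$ be $\mf n_-$-modules and $v\in M=\bigotimes_jM_j$. Let
$y_1,\dots,y_m\in\mf n_-$ be attached to further distinct points $w_1,\dots,w_m$. The
weight function of \cite{SV91,FFR94} is defined by $\psi(\,;v)=v$ and
\begin{align*}
\psi(y_1,\dots,y_m;v)={}&\sum_{j=1}^N\frac{\psi(y_1,\dots,y_{m-1};y_m^{(j)}v)}{w_m-z_j}\\
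&+\sum_{k<m}\frac{\psi(y_1,\dots,[y_m,y_k],\dots,y_{m-1};v)}{w_m-w_k}\,.
\end{align*}
In this recursion, $w_1$ behaves as a marked point carrying the adjoint module
$\mf n_-$. Hence
\begin{equation}\label{eq:rec}
\psi(y_1,\dots,y_m;v)=\mu\big(\psi(y_2,\dots,y_m;v\otimes y_1)\big)\,,\qquad
\mu(u\otimes y)=\sum_j\frac{y^{(j)}u}{w_1-z_j}\,.
\end{equation}

Now let $\chi\in\h$, let $M_j$ be a module with highest weight $\lambda_j$, and let
$v$ be the product of the highest vectors. Choose $i_1,\dots,i_m\in I$, and put
$y_k=f_{\alpha_{i_k}}$, $\psi=\psi(y_1,\dots,y_m;v)$ and
\begin{equation}\label{eq:nu}
\nu(z)=\chi+\sum_j\frac{\lambda_j}{z-z_j}-\sum_k\frac{\alpha_{i_k}}{z-w_k}\,.
\end{equation}
The \emph{Bethe equations} say that, for each $k$, the Laurent expansion of
$(\alpha_{i_k}|\nu(z))$ at $w_k$ has no constant term.

\begin{theorem}\label{thm:bethe}
Let $\ev(Z)$ be one of the series of Theorem \ref{thm:infinity} or \ref{thm:site},
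with $\chi\in\h$ and $\hbar=1$. If the Bethe equations hold, then
$$
\ev(Z)\,\psi=\HC(Z)\big(\nu(z),\nu'(z),\dots\big)\,\psi\,.
$$
In particular, the eigenvalues of the $\ev(Z_a)$ determine the Bethe roots.
\end{theorem}
\begin{proof}
We use induction on $m$, for all $N$ at once. For $m=0$ the claim is the definition of
$\HC$. For $m>0$ we treat $w_1$ as a new marked point, as in \cite{FFR94}, but without
Wakimoto modules.

Put $\alpha=\alpha_{i_1}$. In the contragredient Verma module of highest weight zero,
the highest vector $v_0$ spans a trivial submodule. Take $u_1$ of weight $-\alpha$
with $e_\alpha u_1=v_0$, and let $E$ be the submodule generated by $u_1$. Then
$E=\C v_0\oplus E_-$, where $E_-$ is the sum of the non-zero weight spaces, and
$E/\C v_0$ has highest weight $-\alpha$.

Define a weight preserving map $\pi:E_-\to\mf n_-$ by $xu=(x|\pi u)v_0$, for $u$ of
weight $-\beta$ and $x\in\g_\beta$. It is a map of $\mf n_-$-modules. Indeed, if
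$y\in\mf n_-$ is a root vector and $xyu$ has weight zero, then $xu=0$, so that
$xyu=[x,y]u$. Also $\pi u_1=f_\alpha$.

Place $E$ at $w_1$, and let
$\tilde\psi=\psi(y_2,\dots,y_m;v\otimes u_1)\in M\otimes E_-$. Its image in
$M\otimes E/\C v_0$ is a Bethe vector with $m-1$ roots and with the same function
\eqref{eq:nu}. Let $\theta$ be the claimed eigenvalue. By induction,
\begin{equation}\label{eq:ind}
(\ev(Z)-\theta)\,\tilde\psi\in M\otimes v_0
\end{equation}
coefficient by coefficient. Let $H$ be the Hamiltonian \eqref{eq:H} of the new point.
We include $Z=S$ in the induction and take the residue of \eqref{eq:ind} at $w_1$. By
the Bethe equation at $w_1$, this gives $H\tilde\psi\in M\otimes v_0$.

Only the terms of $H$ in which $e_\beta$ acts on $E$ contribute to this component.
Hence, by \eqref{eq:rec},
$$
H\tilde\psi=\mu\big((1\otimes\pi)\tilde\psi\big)\otimes v_0=\psi\otimes v_0\,.
$$
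Finally, $H$ commutes with $\ev(Z)$ and kills $M\otimes v_0$. Applying it to
\eqref{eq:ind}, we get $(\ev(Z)-\theta)(\psi\otimes v_0)=0$. This is the claim, since
$\g$ acts trivially on $v_0$.
\end{proof}

\subsection{Quantization of the monodromy}

Let $\g$ be untwisted affine, let $\chi\in\h$, and let $\varphi(z)=(K|\Gamma(z))$,
with $\Gamma(z)$ as in \eqref{eq:lax}. Consider the normally ordered series
$\sum\hbar^km_-Fm_+$ of weight zero in the generators of $U_\hbar$, where $F$ is a
holomorphic function of the Cartan generators, on an open subset of $\h^N$. They form
an algebra, as in Lemma \ref{lem:ext}.

\begin{theorem}\label{thm:main}
For every finite-dimensional $\mathring\g$-module $V$ there is
$T_V\in\mf z(\OO(\Omega))$ with the following properties, for all $N$ and all
$z_1,\dots,z_N$.
\begin{enumerate}[(a)]
\item For any $\chi\in\h$ and $z\neq z_j$, the element $T_V(z)=\ev(T_V)$ is such a
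series, with coefficients holomorphic on the whole set $\varphi(z)\neq0$. At
$\hbar=0$ it is the trace of the monodromy $\tau_V(\Gamma(z))$. For all $V,V',z,w$,
$$
[T_V(z),T_{V'}(w)]=0\,,\qquad[T_V(z),H_j]=0\,.
$$
For $\chi=0$, the $T_V(z)$ commute with the diagonal action of $\g$.
\item For the Kondo model $\chi=D$, the expansion of $T_V(z)$ at infinity lies in
$\widehat U_\hbar[[z^{-1}]]$, and at $\hbar=0$ it is the expansion of
$\tau_V(\Gamma(z))$. At $\hbar=1$ the coefficients are commuting
$\mathring\g$-invariant operators on every tensor product of highest weight modules,
of arbitrary levels. Their eigenvalues on Bethe vectors are given by the function
$\HC(T_V)$ of the affine oper attached to \eqref{eq:nu}.
\end{enumerate}
\end{theorem}
\begin{proof}
The restriction of $\tau_V$ to $\Omega$ is the character of $V$ at
$\exp(-2\pi i\,\mathring\nu/\varphi)$, which is a holomorphic function on $X$. By
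Theorem \ref{thm:opers} it lifts to an element $T_V$ of the center.

The part of order zero of $T_V$ and the Taylor series of $\tau_V$ along $\Omega$ are
both cocycles modulo terms of positive order, and they have the same restriction to
$\h$. By Proposition \ref{prop:red}, applied with $J=\emptyset$ and $k=1$ over the
field of fractions, they coincide.

The map $\ev$ sends terms of order $k$ to multiples of $\hbar^k$, does not lower the
height, and sends $F(\nu)$ to a function holomorphic where $\varphi(z)\neq0$. So it is
continuous, for one point and for two, and (a) follows from $(*)$. For (b), expand the
coefficients of $T_V$ at $D\in\Omega$ and apply Theorems \ref{thm:infinity} and
\ref{thm:bethe}.
\end{proof}

\begin{remark}
The lift $T_V$ is unique only up to elements of the center of positive order, which
are described by Theorem \ref{thm:opers}. We have not compared it with the particular
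renormalization schemes of \cite{BG04,GLW20}, and we make no claim about convergence
in $\hbar$ or in the coupling.
\end{remark}

\end{document}
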